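# Jacquet functors of general linear groups are not multiplicity free

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aizenbud and Gourevitch asked whether the Jacquet functor from $\mathrm{GL}_n(F)$ to an arbitrary Levi subgroup is multiplicity free when $F$ is a local field. We show that the answer is no over every local field, even for maximal Levi subgroups: every Littlewood–Richardson coefficient occurs as a multiplicity. The reason is that parabolic induction, after some representations are inverted, contains the tensor category $\mathrm{Rep}\,\mathrm{GL}_k(\mathbb C)$ for every $k$. For non-Archimedean $F$, we also determine the families of Levi subgroups on which the multiplicities stay bounded.

## 1. Introduction

Let $F$ be a local field, $G_n=\mathrm{GL}_n(F)$ and $\nu=|\det|_F$. Representations are complex, smooth and of finite length. For Archimedean $F$ they are Casselman–Wallach representations, subrepresentations are closed, and maps are continuous. Normalized parabolic induction is denoted by $\times$.

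For a composition $\mathbf n=(n_1,\dots,n_l)$ of $n$, let $J$ be the Jacquet functor from $G_n$ to $M=\prod G_{n_i}$. By Frobenius reciprocity,

$$\operatorname{mult}_F(\mathbf n):=\sup_{\pi,\rho}\dim\operatorname{Hom}_M(J(\pi),\rho)=\sup_{\pi,\rho_i}\dim\operatorname{Hom}_{G_n}(\pi,\rho_1\times\dots\times\rho_l),$$

where $\pi$, $\rho$ and the $\rho_i$ are irreducible. The functor is *multiplicity free* if this number is $1$.

### Previous results

Aizenbud and Gourevitch [AG] proved that $\operatorname{mult}_F(n,k)=1$ for $k\le2$ and $F$ non-Archimedean. They conjectured the Archimedean analogue and asked what happens for arbitrary Levi subgroups.

The strongest general result since then is due to Lapid and Mínguez [LM1], following Kang, Kashiwara, Kim and Oh [KKKO]. For non-Archimedean $F$, the product $\rho_1\times\rho_2$ has irreducible socle whenever $\rho_1\times\rho_1$ or $\rho_2\times\rho_2$ is irreducible. Recent work of Lapid–Mínguez [LM3] and Droschl [Dr] verifies this hypothesis, and computes the socle, for representations attached to rigid components of Lusztig's nilpotent varieties. Other special cases are treated in [DV].

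Much less is known when both squares are reducible. Leclerc [Le] found the first irreducible representation with reducible square; its square is a sum of two distinct irreducibles [LM2, §3]. Brito and Chari [BC] found further examples inside products of Kirillov–Reshetikhin modules. Higher Jordan–Hölder multiplicities are familiar. To our knowledge, however, no example with $\operatorname{mult}_F(\mathbf n)>1$ was known over a local field.

### New results

Put $N_k=2k^2$ if $F$ is non-Archimedean, $N_k=4k$ if $F=\mathbb R$, and $N_k=2k$ if $F=\mathbb C$. Let $\mathcal P_{k,r}$ be the set of partitions with at most $k$ parts, each at most $r$.

**Theorem A.** *Fix a local field $F$ and $k\ge1$. There are pairwise non-isomorphic irreducible representations $\Pi_{r,\lambda}$ of $G_{rN_k}$, for $r\ge1$ and $\lambda\in\mathcal P_{k,r}$, such that*

$$\Pi_{r,\lambda}\times\Pi_{s,\mu}\;\cong\bigoplus_{\kappa\in\mathcal P_{k,r+s}}\Pi_{r+s,\kappa}^{\oplus c^\kappa_{\lambda\mu}},\tag{1}$$

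*where $c^\kappa_{\lambda\mu}$ is the Littlewood–Richardson coefficient. In particular, every Littlewood–Richardson coefficient equals $\dim\operatorname{Hom}_M(J(\pi),\rho)$ for some maximal Levi subgroup $M$ and some irreducible $\pi,\rho$.*

For example, take $k=2$. The cube of $\Pi_{1,(1)}$ contains $\Pi_{3,(2,1)}$ twice as a direct summand. Thus $\operatorname{mult}_F(8,8,8)\ge2$ for non-Archimedean $F$, and $\operatorname{mult}_{\mathbb C}(4,4,4)\ge2$. For $k=3$, the equality $c^{(3,2,1)}_{(2,1),(2,1)}=2$ gives $\operatorname{mult}_F(36,36)\ge2$ and $\operatorname{mult}_{\mathbb C}(12,12)\ge2$ in the same way.

**Theorem B.** *Let $h=n-\max_i n_i\ge1$. Over every local field,*

$$\operatorname{mult}_F(\mathbf n)\ge2^{\lfloor h/72\rfloor}.$$

*If $F$ is non-Archimedean, then $\operatorname{mult}_F(\mathbf n)\le(2h)^h$, and $\operatorname{mult}_F(\mathbf n)\le h!$ for maximal Levi subgroups. Hence, for such $F$, the multiplicities are bounded on a family of Levi subgroups if and only if $h$ is bounded on that family.*

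The preliminary lemmas also give the Archimedean statement conjectured in [AG].

**Theorem C.** *If $F=\mathbb R$ or $\mathbb C$ and $k\le2$, then $\operatorname{mult}_F(n,k)=1$.*

We do not determine the smallest Levi subgroup for which multiplicity one fails.

### Method

We start with two suitable representations $P,Q$. They are twists of a Speh representation, or characters if $F=\mathbb C$. Intertwining operators make the category generated by the composition factors of $P\times Q$ symmetric monoidal. After localization, $P\times Q$ becomes an algebra with a natural derivation. The derivation shows that its composition factors include the exterior powers of one simple object. Tannakian duality then produces a group, which we identify with $\mathrm{GL}_k$.

The use of intertwining operators follows [KKKO, LM1], and the localization follows [KKOP]. The construction of duals from a top exterior power goes back to Doplicher and Roberts [DR]. Theorem A resembles the imaginary Schur–Weyl duality of Kleshchev and Muth [KM], which concerns quiver Hecke algebras of affine type.

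## 2. Intertwining operators

The product $\times$ is associative and exact in each variable. The Grothendieck ring $\mathcal K_F$ is a polynomial ring on the essentially square-integrable representations. In particular it is a commutative domain.

Let

$$T_{M,M'}(s):M\nu^s\times M'\longrightarrow M'\times M\nu^s$$

be the standard intertwining operator, realized on spaces independent of $s$; see [Wd, Ch. IV] and [Wl, Ch. 10]. It is meromorphic in $s$, natural in $M$ and $M'$, and not identically zero if $M,M'\ne0$. It satisfies

$$\begin{aligned}T_{M,X\times X'}&=(1\times T_{M,X'})(T_{M,X}\times1),\\ T_{M\times M',X}&=(T_{M,X}\times1)(1\times T_{M',X}).\end{aligned}\tag{2}$$

For nonzero $M,M'$, write

$$T_{M,M'}(s)=s^{-o(M,M')}\bigl(R_{M,M'}+O(s)\bigr),\qquad R_{M,M'}\ne0.$$

Then $R_{M,M'}:M\times M'\to M'\times M$ is a morphism. Call the pair $(M,M')$ *regular* if $R_{M,M'}$ is an isomorphism. We use three properties.

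* **(R1)** If $M\times M'$ is irreducible, then $(M,M')$ and $(M',M)$ are regular.
* **(R2)** Regularity is preserved by products in either variable. The orders $o$ add, and the operators $R$ satisfy (2).
* **(R3)** Regularity passes to nonzero subquotients in either variable, with the same order and the induced operator $R$. It also passes to direct sums of pairs of equal order.

For (R3), note that $s^{o}T(s)$ induces the corresponding operator on a subrepresentation or a quotient. Its value at $0$ is injective or surjective, respectively. It is therefore bijective, because source and target have equal length.

The next two lemmas are due to [KKKO, LM1] in the non-Archimedean setting. We give proofs valid for every $F$.

**Lemma 2.1.** *Let $X\subset M_1\times M_2$ and $Y\subset M_2\times M_3$ be subrepresentations with $X\times M_3\subset M_1\times Y$. Then there is a subrepresentation $Z\subset M_2$ with $X\subset M_1\times Z$ and $Z\times M_3\subset Y$.*

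*Proof.* Let $M_i$ be a representation of $G_{n_i}$, and regard elements of induced representations as functions. Let $Z$ be the closed span of the vectors $(\ell\otimes1)f(1)$, where $f\in X$ and $\ell$ is a continuous functional on $M_1$. This is a subrepresentation of $M_2$. Since $X$ is stable under right translation, $X\subset M_1\times Z$.

Restrict a function to $\operatorname{diag}(1,G_{n_2+n_3})$, apply $\ell$, and multiply by the power of $\nu$ required by the normalization. This defines a map

$$t_\ell:M_1\times M_2\times M_3\to M_2\times M_3$$

that sends $M_1\times Y$ into $Y$.

Take $f\in X$, $v\in M_3$, and a test function $\psi$ on the lower block unipotent group of type $(n_1+n_2,n_3)$. There is an element of $X\times M_3$, supported in the open cell, with values $\psi(u)f\otimes v$. Its image under $t_\ell$ lies in $Y$. This image is supported in the open cell of type $(n_2,n_3)$, where its values are

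$$\psi(\operatorname{diag}(1,u))\,(\ell\otimes1)f(1)\otimes v.$$

By a partition of unity, translates of such elements span a dense subspace of $Z\times M_3$. In the non-Archimedean case they span the whole space. ∎

**Lemma 2.2.** *Suppose that $P\times P$ and $M$ are irreducible. Then $S=\operatorname{im}R_{M,P}$ is the unique irreducible subrepresentation of $P\times M$. Moreover, $R_{P\times M,P}$ is a nonzero multiple of $1\times R_{M,P}$, and it does not vanish on $S\times P$.*

*Proof.* Put $R=R_{M,P}$. By Schur's lemma $R_{P,P}$ is a nonzero scalar, so (2) shows that $R_{P\times M,P}$ is a nonzero multiple of $1\times R$.

Let $0\ne X\subset P\times M$. By naturality, $1\times R$ maps $X\times P$ into $P\times X$. Thus $X\times P\subset P\times R^{-1}(X)$. The subrepresentation $Z$ given by Lemma 2.1 is nonzero, so it equals $M$. Hence $R^{-1}(X)=M\times P$, that is, $S\subset X$.

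If $1\times R$ vanished on $S\times P$, then Lemma 2.1 with $X=S$ and $Y=\ker R$ would give $R=0$. ∎

## 3. A criterion for the Littlewood–Richardson rule

**Theorem 3.1.** *Let $P,Q$ be irreducible. Let $\pi_0,\dots,\pi_k$, with $k\ge1$, be the composition factors of $P\times Q$, listed with multiplicity. Assume that:*

1. *$P\times P$ is irreducible;*
2. *$P\times\pi_i$ and $Q\times\pi_i$ are irreducible for all $i$;*
3. *$[\pi_0],\dots,[\pi_k]$ are algebraically independent in $\mathcal K_F$.*

*Then, after renumbering the $\pi_i$, there are pairwise non-isomorphic irreducible direct summands*

$$\Pi_{r,\lambda}\subset\pi_{\lambda'_1}\times\dots\times\pi_{\lambda'_r}\qquad(\lambda\in\mathcal P_{k,r})$$

*that satisfy (1). Here $\lambda'$ is the transposed partition. With $[\pi_i]=0$ for $i\notin[0,k]$, their classes are*

$$[\Pi_{r,\lambda}]=\det\bigl([\pi_{\lambda'_i-i+j}]\bigr)_{1\le i,j\le r}.\tag{3}$$

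The proof has five steps. Number the factors so that $E=\pi_0$ is the socle of $P\times Q$, which is irreducible by Lemma 2.2.

### Step 1. A symmetric monoidal category

Put $d_i=o(E,P)-o(\pi_i,P)$. We claim that

$$d_0=0,\qquad d_i>0\quad(i>0).\tag{4}$$

By Lemma 2.2, $R_{P\times Q,P}$ is nonzero on $E\times P$. Hence $o(E,P)=o(P\times Q,P)$. The image of this operator is $P\times E$, so it induces zero on $((P\times Q)/E)\times P$. Every composition factor of $(P\times Q)/E$ therefore has strictly smaller order against $P$. This proves (4).

By assumption 2 and (R1)–(R3), each pair $(\pi_i,\pi_j)$ is regular. Its order is

$$o(\pi_i,P)+o(\pi_i,Q)=o(\pi_i,\pi_j)=o(P,\pi_j)+o(Q,\pi_j),$$

and so depends on neither $i$ nor $j$.

By Schur's lemma and (2), $R_{P\times Q,\pi_i}R_{\pi_i,P\times Q}$ is a nonzero scalar $\gamma_i$. Thus $R_{\pi_j,\pi_i}R_{\pi_i,\pi_j}=\gamma_i$ for every $j$. Interchanging $i$ and $j$ shows that all the $\gamma_i$ have a common value $\gamma$.

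In particular $R_{E,E}^2=\gamma$. The representation $E\times E$ embeds in $P\times(Q\times E)$, so it is indecomposable by Lemma 2.2. Therefore $R_{E,E}$ is a scalar $\alpha$, with $\alpha^2=\gamma$.

Define the following full subcategories of representations.

* $\mathcal B_{a,b}$ consists of the subquotients of finite direct sums of products of $a$ copies of $P$ and $b$ copies of $Q$, in any order.
* $\mathcal A_{r,d}\subset\mathcal B_{r,r}$ consists of the subquotients of finite direct sums of products $\pi_{i_1}\times\dots\times\pi_{i_r}$ with $d_{i_1}+\dots+d_{i_r}=d$.

Let $\mathcal B=\bigoplus\mathcal B_{a,b}$ be the formal direct sum. For nonzero $M\in\mathcal A_{r,d}$ and $X\in\mathcal B_{a,b}$, the pair $(M,X)$ is regular, and its order depends only on $r,d,a,b$. In particular $o(M,P)=r\,o(E,P)-d$, so distinct $\mathcal A_{r,d}$ have no common simple object. Hence $\mathcal A=\bigoplus\mathcal A_{r,d}$ is a full monoidal subcategory of $\mathcal B$, closed under subquotients. We call $d$ the *degree*.

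For such $M$ and $X$, set

$$\beta_{M,X}=\alpha^{-ra}R_{M,X}:M\times X\xrightarrow{\ \sim\ }X\times M,$$

and extend additively. These isomorphisms are natural in both variables and satisfy (2). The identity $\beta_{M',M}\beta_{M,M'}=1$ holds for the $\pi_i$. It therefore holds for their products, direct sums and subquotients. So $\beta$ makes $\mathcal A$ symmetric monoidal, and $\beta_{E,E}=1$.

### Step 2. Localization

Let $\Sigma$ consist of the nonzero $L\in\mathcal A$ with $\beta_{L,L}=1$. It contains $E$ and is closed under products. Each $L\in\Sigma$ is indecomposable, and so lies in a single $\mathcal A_{r,d}$.

**Lemma 3.2.** *For $L\in\Sigma$ and $X\in\mathcal B$, every subobject of $L\times X$ has the form $L\times Z$ with $Z\subset X$. The functor $L\times-$ is fully faithful on $\mathcal B$.*

*Proof.* We may assume $X\in\mathcal B_{a,b}$. Let $Y\subset L\times X$. Since $\beta_{L,L\times X}=1\times\beta_{L,X}$, naturality gives

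$$Y\times L=L\times\beta_{L,X}(Y)\quad\text{inside }L\times X\times L.$$

Lemma 2.1 yields $Z\subset X$ with $Y\subset L\times Z$ and $Z\times L\subset\beta_{L,X}(Y)$. The second inclusion says that $L\times Z\subset Y$, so $Y=L\times Z$.

The functor is exact and kills no nonzero object, so it is faithful. The graph of a morphism $L\times X\to L\times X'$ has the form $L\times\Gamma$ with $\Gamma\subset X\oplus X'$. The projection $\Gamma\to X$ is then an isomorphism, which proves fullness. ∎

We now invert $\Sigma$. The localization of [KKOP, §2] applies to any family of objects with half-braidings for which $\beta_{L,L}$ and $\beta_{L',L}\beta_{L,L'}$ are nonzero scalars. From an abelian monoidal category with exact product, it produces another such category in which the given objects are invertible.

By Lemma 3.2, the resulting category $\widetilde{\mathcal B}$ has a simple description. Its objects are fractions $X/L$, with $X\in\mathcal B$ and $L\in\Sigma$, and

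$$\operatorname{Hom}(X/L,X'/L')=\operatorname{Hom}_{\mathcal B}(X\times L',X'\times L).$$

To compose or multiply morphisms, one takes products, moves factors from $\Sigma$ using $\beta$, and cancels them using Lemma 3.2. There is no ambiguity, because $\beta$ is symmetric on $\mathcal A$ and $\beta_{L,L}=1$.

Write $\otimes$ for the product in $\widetilde{\mathcal B}$ and $\mathbf 1$ for its unit. This description gives the following facts.

* $\mathcal B$ is a full monoidal subcategory of $\widetilde{\mathcal B}$, closed under subquotients. All objects have finite length.
* The Grothendieck ring of $\widetilde{\mathcal B}$ is a localization of a subring of $\mathcal K_F[t_1,t_2]$. It is therefore a domain.
* The fractions $M/L$ with $M\in\mathcal A$ form a symmetric monoidal subcategory $\widetilde{\mathcal A}$, graded by degree and closed under subquotients. The natural isomorphisms $\beta_{M,X}$ extend to $M\in\widetilde{\mathcal A}$ and $X\in\widetilde{\mathcal B}$, and still satisfy (2).

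Put $V_i=\pi_i\otimes E^{-1}$. These objects are simple, $V_0=\mathbf 1$, and $[V_1],\dots,[V_k]$ are algebraically independent.

### Step 3. An algebra and a derivation

Put $Q'=Q\otimes E^{-1}$. The inclusion $E\to P\times Q$ and the surjection $R_{Q,P}:Q\times P\to E$ give morphisms

$$\eta:\mathbf 1\to P\otimes Q',\qquad\epsilon:Q'\otimes P\to\mathbf 1.$$

By the last assertion of Lemma 2.2, the endomorphism $(1\otimes\epsilon)(\eta\otimes1)$ of $P$ is nonzero. Rescale $\epsilon$ to make it the identity. The endomorphism $z=(\epsilon\otimes1)(1\otimes\eta)$ of $Q'$ is a scalar and satisfies $(1\otimes z)\eta=\eta$. So $z=1$ as well.

Consequently $A=P\otimes Q'$ is an associative algebra, with unit $\eta$ and multiplication $m=1\otimes\epsilon\otimes1$. Its composition factors are $V_0,\dots,V_k$. For every $X$, the object $P\otimes X\otimes Q'$ is an $A$-bimodule, functorially in $X$.

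Choose a simple quotient $V$ of $\ker\epsilon$. It is one of $V_1,\dots,V_k$, so it has positive degree by (4). We obtain a surjection of bimodules

$$\ker m=P\otimes\ker\epsilon\otimes Q'\longrightarrow P\otimes V\otimes Q'.$$

Identify the target with $V\otimes A$ using $\beta_{V,P}$. The right action of $A$ is then $1\otimes m$. By naturality of $\beta_{V,-}$, the left action is $(1\otimes m)(\beta_{V,A}^{-1}\otimes1)$.

Compose this surjection with the universal derivation

$$\partial_0=\eta\otimes1-1\otimes\eta:A\to\ker m.$$

The result is a morphism $\partial:A\to V\otimes A$ that satisfies $\partial\eta=0$ and the Leibniz rule

$$\partial m=(1\otimes m)\bigl(\partial\otimes1+(\beta_{V,A}^{-1}\otimes1)(1\otimes\partial)\bigr).\tag{5}$$

The endomorphism $(1\otimes m)(\partial_0\otimes1)$ of $A\otimes A$ restricts to $-1$ on $\ker m$. So the image of $\partial_0$ generates $\ker m$ as a right module, and therefore $\partial\ne0$.

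If $V=V_i$, then $V\otimes A\cong(P\times(\pi_i\times Q))\otimes E^{-2}$. By Lemma 2.2 this object has simple socle, which must be $V\otimes\mathbf 1$. Hence $\operatorname{im}\partial\supset V\otimes\mathbf 1$. Set $U=\partial^{-1}(V\otimes\mathbf 1)$. Then $\mathbf 1\subset U$, and

$$\partial|_U=\varphi\otimes\eta\quad\text{for a surjection }\varphi:U\to V.$$

**Claim 1.** *Every $V_i$ is a subquotient of a tensor power of $V$.*

Let $A_0=\ker\partial$. By (5), $\partial m$ maps $U\otimes A_0$ onto $V\otimes A_0$. So $V\otimes A_0$ is a subquotient of $A$, and $[V][A_0]$ is a linear combination of $1,[V_1],\dots,[V_k]$. Algebraic independence forces $A_0=\mathbf 1$.

Thus $A/\mathbf 1$ embeds in $V\otimes A$. Each $V_i$ with $i>0$ is therefore a subquotient of some $V\otimes V_j$, and then $d_j=d_i-\deg V<d_i$. The claim follows from (4) by induction on $d_i$.

In particular all degrees are multiples of $\deg V$. We rescale the grading so that $\deg V=1$.

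**Claim 2.** *Let $e_n$ be the sum of all permutations, acting on $V^{\otimes n}$ through $\beta$. There is a chain $\mathbf 1=F_0\subset F_1\subset\dots\subset A$ such that $\operatorname{im}e_n$ is a quotient of $F_n/F_{n-1}$ for each $n\ge1$.*

Let $m_n:U^{\otimes n}\to A$ be the multiplication, with $m_0=\eta$, and let $F_n$ be its image. These images increase because $\mathbf 1\subset U$. Let $\partial^n:A\to V^{\otimes n}\otimes A$ be the $n$-th iterate of $\partial$. By (5),

$$\partial m_n=\sum_{i=1}^n(1\otimes m_{n-1})\varphi_i,$$

where $\varphi_i$ applies $\varphi$ to the $i$-th factor and moves the resulting $V$ to the front using $\beta^{-1}$. Induction on $n$ and naturality of $\beta$ give

$$\partial^nm_n=(e_n\varphi^{\otimes n})\otimes\eta.$$

Since $\partial\eta=0$, it follows that $\partial^{n+1}m_n=0$. So $\partial^n$ kills $F_{n-1}$ and maps $F_n$ onto $\operatorname{im}e_n\otimes\mathbf 1$. This proves Claim 2.

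Now give $\widetilde{\mathcal A}$ the symmetry

$$(-1)^{\deg M\,\deg M'}\beta_{M,M'}.$$

From here on, exterior powers and Schur functors refer to this symmetry. Then $\operatorname{im}e_n=\Lambda^nV$. Since $A$ has length $k+1$, Claim 2 gives:

$$\Lambda^{k+1}V=0,\quad\text{and every }\Lambda^nV\text{ is a subquotient of }A.\tag{6}$$

### Step 4. Existence of duals

Call an object of $\widetilde{\mathcal A}$ *finite* if one of its exterior powers vanishes. Finiteness passes to subquotients by exactness of $\otimes$. It passes to sums and products by the usual formulas for $\Lambda^n(M\oplus M')$ and $\Lambda^n(M\otimes M')$.

Both $E$ and $V$ are finite. By Claim 1, so is every object of $\mathcal A$. An invertible object is finite exactly when its self-symmetry is $+1$, and this property passes to its inverse. Hence every object of $\widetilde{\mathcal A}$ is finite.

We show that every object has a dual. It suffices to treat $0\ne M\in\mathcal A_{r,d}$. Let $D=\Lambda^nM$ be its last nonzero exterior power.

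The functor $\Lambda^2\Lambda^n$ vanishes on $\mathbb C^n$, so it is a sum of Schur functors with more than $n$ rows. Each of these kills $M$, because $\Lambda^{n+1}M=0$. Thus $\Lambda^2D=0$, and $\beta_{D,D}=\pm1$. It follows that $D\otimes D\in\Sigma$, so $D$ is invertible.

Let $i:D\to M\otimes\Lambda^{n-1}M$ and $w:\Lambda^{n-1}M\otimes M\to D$ be the natural inclusion and projection. In $\mathbb Q[S_{n+1}]$, let $a$ be the antisymmetrizing idempotent of the last $n$ letters, and let $s_1=(12)$. Then $a(1-ns_1)a$ is $n+1$ times the full antisymmetrizing idempotent. It therefore acts by zero on $M^{\otimes(n+1)}$, so $as_1a=a/n$ there. Consequently

$$(1\otimes w)(i\otimes1):D\otimes M\to M\otimes D$$

equals $(-1)^{n-1}/n$ times the symmetry.

Put $M'=\Lambda^{n-1}M\otimes D^{-1}$. After rescaling, $i$ and $w$ give morphisms $\mathbf 1\to M\otimes M'$ and $M'\otimes M\to\mathbf 1$ that satisfy the triangle identity on $M$. The triangle composite on $M'$ is then an idempotent, and its image is a dual of $M$.

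### Step 5. The Tannakian group

We use Deligne's theorem [De, 7.1 and 6.20]. A rigid abelian $\mathbb C$-linear symmetric monoidal category with $\operatorname{End}(\mathbf 1)=\mathbb C$ is Tannakian if every object is killed by some exterior power. The tensor subcategory generated by one object is then the representation category of a complex algebraic group, which acts faithfully on that object.

Apply this to $V\in\widetilde{\mathcal A}$. We obtain a full subcategory $\operatorname{Rep}H\subset\widetilde{\mathcal A}$, closed under subquotients, with $H\subset\mathrm{GL}(V)$. By (6), $\dim V\le k$.

* **$H$ is reductive**, because $V$ is faithful and irreducible.
* **$H$ is connected.** If $H/H^\circ$ has order $g$, the class $x$ of its regular representation satisfies $x(x-g)=0$. The Grothendieck ring is a domain, so $x=g$, which forces $g=1$.
* **$H$ has rank at least $k$.** Its representation ring embeds in that of a maximal torus. By Claim 1, it contains the algebraically independent classes $[V_1],\dots,[V_k]$.

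Therefore $\dim V=k$, and $H$ contains a maximal torus of $\mathrm{GL}_k$, which we take to be diagonal. The Lie algebra of $H$ is spanned by matrix units, including all diagonal ones, so it is an associative algebra. It acts irreducibly on $V$. By Burnside's theorem, $H=\mathrm{GL}_k$.

The objects $\Lambda^jV$, for $0\le j\le k$, are now distinct and simple. By (6) they are exactly the composition factors of $A$. Renumber so that $\pi_j=E\otimes\Lambda^jV$, and define

$$\Pi_{r,\lambda}=E^{\otimes r}\otimes S_\lambda V\qquad(\lambda\in\mathcal P_{k,r}).$$

This is a simple direct summand of $\pi_{\lambda'_1}\times\dots\times\pi_{\lambda'_r}$. It thus belongs to $\mathcal B_{r,r}$ and is an irreducible representation in the ordinary sense. Since $\mathcal B\subset\widetilde{\mathcal B}$ is full, these representations are pairwise non-isomorphic, and the tensor product rule for $\mathrm{GL}_k$ gives (1). Formula (3) is the dual Jacobi–Trudi identity. This proves Theorem 3.1. ∎

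## 4. Proof of Theorem A

We find $P,Q$ satisfying the assumptions of Theorem 3.1. These assumptions concern only the Grothendieck ring and its basis of irreducible classes.

### 4.1. Non-Archimedean fields

For integers $a<b$, let $x_{ab}$ be the class of the essentially square-integrable representation attached to the segment $[\nu^a,\nu^{b-1}]$. Put $x_{aa}=1$, and $x_{ab}=0$ for $a>b$.

By [Ze], the ring $\mathcal O=\mathbb Z[x_{ab}:1\le a<b\le3k]$ has a basis of irreducible classes. We view it as the coordinate ring of the group of unitriangular matrices

$$x=\begin{pmatrix}C_1&X&Z\\0&C_2&Y\\0&0&C_3\end{pmatrix}$$

with blocks of size $k$. Define

$$p=\det X,\qquad q=\det Y,\qquad S=XC_2^{-1}Y-Z,\qquad \det(Z+uS)=\sum_{j=0}^kf_ju^j.$$

Setting $u=1$ gives

$$pq=f_0+\dots+f_k.\tag{7}$$

By Tadić's determinantal formula [Ta], $p$ and $q$ are the classes of irreducible representations $P$ and $Q=P\nu^k$ of $G_{k^2}$. They are twists of a Speh representation.

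Call a subspace of $\mathcal O\otimes\mathbb C$ *based* if it is spanned by irreducible classes. Intersections of based subspaces are based. We need four kinds of based subspaces.

**(a) Weight spaces for conjugation by diagonal matrices.** These are obtained by fixing the cuspidal support.

**(b) Invariants of a simple root subgroup, acting on the left or on the right.** The corresponding derivations are

$$D_ix_{ab}=\delta_{ai}x_{i+1,b},\qquad D'_ix_{ab}=\delta_{b,i+1}x_{ai}.$$

By the geometric lemma, they record the part of a maximal Jacquet module on which an outer factor $G_1$ acts by $\nu^i$. In particular, they send classes of representations to classes of representations.

Let $D$ be one of these derivations. For irreducible $\pi$, let $t$ be maximal with $D^t[\pi]\ne0$. Then $D^t[\pi]$ is a positive multiple of one irreducible class, and this class together with $t$ determines $\pi$ [Ja, Mi]. Now suppose that $Df=0$, and take the largest such $t$ among the irreducibles occurring in $f$. Then $D^tf\ne0$, so $t=0$. Hence $\ker D$ is based.

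**(c) Powers of the ideal $\mathfrak a$ generated by the entries of $Z$.** These entries correspond to the segments containing $[\nu^k,\nu^{2k}]$. Replacing two linked segments by their union and intersection never decreases the number of such segments. The assertion follows from the unitriangularity between standard and irreducible classes [Ze, §7].

**(d) Powers of the ideal $\mathfrak b$ generated by the entries of $S$.** The Zelevinsky involution is the ring automorphism $x_{ab}\mapsto(-1)^{b-a}(x^{-1})_{ab}$, and it permutes the irreducible classes [Ze, Au]. The upper right block of $x^{-1}$ is $C_1^{-1}SC_3^{-1}$. So the involution carries $\mathfrak a$ to $\mathfrak b$.

Let $W_{a,b}$ be the space of polynomials that have the weight of $p^aq^b$ and are invariant under left and right multiplication by block diagonal unitriangular matrices. It is based by (a) and (b). Direct substitution shows that $p\in W_{1,0}$, $q\in W_{0,1}$ and $f_j\in W_{1,1}$.

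**Lemma 4.1.** *We have $W_{2,0}=\mathbb Cp^2$. If $\min(a,b)=1$, then*

$$W_{a,b}\cap\mathfrak a^{k-j}\cap\mathfrak b^j=\mathbb C\,p^{a-1}q^{b-1}f_j\qquad(0\le j\le k).$$

*Proof.* An element $f\in W_{a,b}$ is determined by its restriction $f(X,Y,Z)$ to $C_1=C_2=C_3=1$. Let $\mathrm{GL}_k^3$ act on such matrices by conjugation. The restriction is a highest weight vector, and its weight extends to a character of $\mathrm{GL}_k^3$. It therefore transforms by that character. For invertible $X,Y$ this gives

$$f(X,Y,Z)=(\det X)^a(\det Y)^b\,\phi(X^{-1}ZY^{-1}),$$

where $\phi(Z)=f(1,1,Z)$ is a symmetric polynomial in the eigenvalues of $Z$.

Take $X,Y,Z$ diagonal. Since $f$ is a polynomial, $\phi$ has degree at most $\min(a,b)$ in each eigenvalue. This proves the first assertion.

If $\min(a,b)=1$, then $\phi$ is a linear combination of elementary symmetric functions. Thus $f$ is determined by $\phi(t\cdot1)$, which is a polynomial in $t$ of degree at most $k$. On the line $X=Y=1$, $Z=t\cdot1$, we have $S=(1-t)\cdot1$. So membership in $\mathfrak a^{k-j}\cap\mathfrak b^j$ makes $\phi(t\cdot1)$ divisible by $t^{k-j}(1-t)^j$. The intersection therefore has dimension at most one. It visibly contains $p^{a-1}q^{b-1}f_j$. ∎

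The lines in Lemma 4.1 are based. Hence each of $p^2$, $f_j$, $pf_j$, $qf_j$ is an integer multiple of an irreducible class. Each takes the value $1$ at the integer point

$$C_i=X=Y=1,\qquad Z=\operatorname{diag}(0_j,1_{k-j}),$$

so the multiples are $\pm1$. The elements $p^2$, $pq$, $p^2q$ and $pq^2$ are classes of representations. By (7), all the signs are therefore positive.

Thus $P\times Q$ has composition factors with classes $f_0,\dots,f_k$, and assumptions 1 and 2 of Theorem 3.1 hold. Finally, $Z$ and $S$ can be prescribed independently, so $\det(Z+uS)$ can be any polynomial of degree at most $k$. This gives assumption 3, and proves Theorem A for non-Archimedean $F$.

For $k=2$, the class $f_1$ is a twist of Leclerc's representation, and (1) recovers the known decomposition of its square.

### 4.2. The complex field

For $1\le a,b\le2k$, let $y_{ab}\in\mathcal K_{\mathbb C}$ be the class of the character $z\mapsto z^b\bar z^a$. The polynomial ring $\mathbb Z[y_{ab}]$ is spanned by irreducible classes, since it is defined by a condition on infinitesimal characters. For the same reason, each of these classes is homogeneous in every row of the matrix $y=(y_{ab})$.

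Let $P=\nu^{(k+1)/2}$ and $Q=P\nu^k$, as characters of $\mathrm{GL}_k(\mathbb C)$. The character formula for the trivial representation gives

$$[P]=\det(y_{ab})_{a,b\le k},\qquad[Q]=\det(y_{ab})_{a,b>k}.$$

Chan and Wong [CW, Theorem 1.1] construct exact functors from Harish-Chandra modules of complex general linear groups to graded Hecke algebra modules. These functors respect parabolic induction, and send standard modules to standard modules or zero, and irreducible modules to irreducible modules or zero. After a twist by $\det^l$, their result says the following on Grothendieck rings. For each $l\ge0$, the ring homomorphism

$$\theta_l:y_{ab}\longmapsto x_{a,b+l}$$

sends each irreducible class to an irreducible class or to zero.

The map $\theta_k$ is the substitution $y=\left(\begin{smallmatrix}X&Z\\C_2&Y\end{smallmatrix}\right)$. It sends $[P]$ to $p$ and $[Q]$ to $q$. We claim that it kills no irreducible class $f$ occurring in $[P]^a[Q]^b$.

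First apply the injective map $\theta_{2k}$. For $1\le i<2k$ with $i\ne k$, the derivation $D_i$ kills $\theta_{2k}([P]^a[Q]^b)$. By positivity it kills $\theta_{2k}(f)$. So $f$ is invariant under left multiplication by the upper unitriangular subgroup of $\mathrm{GL}_k\times\mathrm{GL}_k$.

Moreover, $f$ has degree $a$ in each of the first $k$ rows and degree $b$ in each of the others. It therefore transforms by a character under the left action of $\mathrm{GL}_k\times\mathrm{GL}_k$. This action brings a generic matrix to one whose lower left block is the identity. Hence $\theta_k(f)\ne0$, as claimed.

It follows that products of $P$ and $Q$ have the same lengths as in §4.1. So $P\times P$ is irreducible, and each of $P\times Q$, $P\times P\times Q$ and $P\times Q\times Q$ has length $k+1$. This gives assumptions 1 and 2. The composition factors of $P\times Q$ map to $f_0,\dots,f_k$, which gives assumption 3.

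### 4.3. The real field

Send $y_{ab}$ to the essentially discrete series representation of $\mathrm{GL}_2(\mathbb R)$ whose Langlands parameter is induced from $z^{b+2k}\bar z^a$. This defines an injective ring homomorphism $\mathbb Z[y_{ab}]\to\mathcal K_{\mathbb R}$.

In the good range, cohomological induction is exact, preserves irreducibility, and takes standard modules to the corresponding standard modules; see [SV, §4] and [KV, Chs. VIII and XI]. Apply it from $\mathrm{GL}_n(\mathbb C)$ to $\mathrm{GL}_{2n}(\mathbb R)$, after the character twist that produces the parameters above. We are in the good range, because $b+2k>a$ for all $a,b\in[1,2k]$.

This functor agrees with our homomorphism on standard classes, and hence on all classes. So the homomorphism preserves irreducible classes. The images of $P$ and $Q$ are thus representations of $\mathrm{GL}_{2k}(\mathbb R)$ that satisfy the assumptions of Theorem 3.1. This completes the proof of Theorem A. ∎

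## 5. Proof of Theorem B

### The lower bound

Take $k=3$, $\sigma=\Pi_{2,(2,1)}$ and $\tau=\Pi_{4,(3,2,1)}$. Then $\tau^{\oplus2}\subset\sigma\times\sigma$. The representation $\sigma$ lives on $G_{2N_3}$, and $2N_3\le36$.

Choose $j$ such that $a=\sum_{i<j}n_i$ and $b=\sum_{i>j}n_i$ are both at most $n/2$. Then $a+b\ge h$. Cut $\mathbf n$ before the $j$-th block if $a\ge b$, and after it otherwise. The two resulting parts have sums $n',n''\ge h/2$.

Put $t=\lfloor h/72\rfloor$, and choose generic $s_1,\dots,s_t\in\mathbb C$. Define representations $\rho'$ of $G_{n'}$ and $\rho''$ of $G_{n''}$ by multiplying $\sigma\nu^{s_1}\times\dots\times\sigma\nu^{s_t}$ by the required numbers of further, independently chosen, generic unramified characters of $G_1$.

A product of generic twists of irreducible representations is irreducible, and so does not depend on the order of its factors. Hence $\rho'$ and $\rho''$ are irreducible, and

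$$\rho'\times\rho''\cong(\sigma\times\sigma)\nu^{s_1}\times\dots\times(\sigma\times\sigma)\nu^{s_t}\times\xi,$$

where $\xi$ is the product of the added characters. This contains a direct sum of $2^t$ copies of the irreducible representation $\tau\nu^{s_1}\times\dots\times\tau\nu^{s_t}\times\xi$.

Both $\rho'$ and $\rho''$ embed in principal series. For Archimedean $F$ this is Casselman's theorem, and otherwise it follows from their cuspidal supports. By induction in stages and exactness, each embeds in a product of irreducible representations with any prescribed block sizes. Taking the block sizes from the two parts of $\mathbf n$ gives $\operatorname{mult}_F(\mathbf n)\ge2^t$.

### The upper bound

Let $F$ be non-Archimedean. For a multisegment $\mathfrak m$, let $I(\mathfrak m)$ be the product of the associated essentially square-integrable representations, ordered so that its socle is the Langlands subrepresentation $L(\mathfrak m)$. Then

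$$\dim\operatorname{Hom}(L(\mathfrak m),I(\mathfrak n))=\delta_{\mathfrak m\mathfrak n}.\tag{8}$$

Let $\omega$ be an irreducible cuspidal representation. We define two kinds of moves on multisegments.

* A *left $\omega$-move* adds the segment $[\omega]$, or replaces a segment $[\alpha,\omega\nu^{-1}]$ by $[\alpha,\omega]$. Its *label* is the starting point of the new segment.
* A *right $\omega$-move* adds $[\omega]$, or replaces a segment $[\omega\nu,\alpha]$ by $[\omega,\alpha]$. Its *label* is the endpoint of the new segment.

Given $\omega$, a move of either kind is determined by its label.

**Lemma 5.1.** *The representation $\omega\times I(\mathfrak n)$ has a filtration whose successive quotients embed in the $I(\mathfrak n')$, where $\mathfrak n'$ runs once through the results of left $\omega$-moves on $\mathfrak n$. The same holds for $I(\mathfrak n)\times\omega$ and right moves.*

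*Proof.* Order the cuspidal representations totally, so that $\alpha<\alpha\nu$. Then $I(\mathfrak n)=\prod_\alpha I_\alpha$ in increasing order, where $I_\alpha$ is the irreducible product belonging to the segments that start at $\alpha$. We move $\omega$ successively past the factors $I_\alpha$ with $\alpha<\omega$.

If $[\alpha,\omega\nu^{-1}]$ does not occur in $\mathfrak n$, then $\omega\times I_\alpha\cong I_\alpha\times\omega$.

Otherwise, let $I'_\alpha$ be obtained from $I_\alpha$ by replacing one copy of that segment by $[\alpha,\omega]$. This is the only possible union-and-intersection operation on the multisegment of $\omega\times I_\alpha$. So this standard module has just two distinct composition factors: its Langlands quotient and the generic representation $I'_\alpha$. Each occurs once, the latter by uniqueness of Whittaker functionals. The Langlands quotient embeds in $I_\alpha\times\omega$, which gives an exact sequence

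$$0\to I'_\alpha\to\omega\times I_\alpha\to I_\alpha\times\omega.$$

We obtain a chain of morphisms from $\omega\times I(\mathfrak n)$ to $I(\mathfrak n+[\omega])$. Their nonzero kernels are the remaining $I(\mathfrak n')$. The kernels of the successive composites give the required filtration.

For right moves, apply the automorphism $g\mapsto w_0\,{}^tg^{-1}w_0$. It reverses products and takes irreducible representations to their contragredients. ∎

Let $L(\mathfrak n)$ be the factor $\rho_i$ on a largest block. Embed all other factors in products of cuspidal representations. Then

$$\rho_1\times\dots\times\rho_l\hookrightarrow\omega_u\times\dots\times\omega_1\times I(\mathfrak n)\times\omega'_1\times\dots\times\omega'_v,\qquad u+v\le h.$$

By Lemma 5.1 and (8), $\dim\operatorname{Hom}(L(\mathfrak m),\rho_1\times\dots\times\rho_l)$ is at most the number of sequences of moves from $\mathfrak n$ to $\mathfrak m$ of the following form: left moves for $\omega_1,\dots,\omega_u$, followed by right moves for $\omega'_1,\dots,\omega'_v$. Assume that such a sequence exists.

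Let $\ell_\alpha$ be the total length of the segments starting at $\alpha$. A left move with label $\alpha$ increases $\ell_\alpha$ by one and leaves the other such numbers unchanged. The right moves change $\ell_\alpha$ only for $\alpha$ in the set $\Omega=\{\omega'_i,\ \omega'_i\nu:1\le i\le v\}$. So every label of a left move lies in the fixed set

$$\Omega\cup\{\alpha\notin\Omega:\ell_\alpha(\mathfrak m)\ne\ell_\alpha(\mathfrak n)\},$$

which has at most $2v+u$ elements.

Once the left moves are chosen, the same count with endpoints determines the multiset of labels of the right moves. The number of sequences is therefore at most

$$(u+2v)^u\,v!\le(2h)^h.$$

For a maximal Levi subgroup we may assume that $u=0$, by applying the automorphism above. The bound is then $h!$. ∎

## 6. Proof of Theorem C

By Lemma 2.2 and the automorphism that reverses products, it suffices to show that $\rho\times\rho$ is irreducible for every irreducible $\rho$ of $G_1$ or $G_2$. There are three cases.

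If $\rho$ is a character or is essentially square-integrable, then a twist of $\rho$ is unitary. The assertion follows from the irreducibility of unitary induction [Ba].

If $\rho=\chi_1\times\chi_2$ is an irreducible principal series, then $\rho\times\rho$ is irreducible too. Indeed, a principal series of a general linear group is irreducible as soon as all products of two of its inducing characters are [SV].

Otherwise $\rho$ is finite-dimensional. Over $\mathbb R$, write $\rho=\chi\otimes\operatorname{Sym}^m$, where $\chi$ is a character of $G_2$. The irreducible representation $\chi\times\chi$ has infinitesimal character $(x+1,x,x+1,x)$ for some $x$. The translation functor to

$$(x+1+m,\ x,\ x+1+m,\ x)$$

is an equivalence, because the two parameters lie in the same facet [KV, Ch. VII]. By the tensor identity, it sends $\chi\times\chi$ to $\rho\times\rho$: only the Levi constituent with highest weight $(m,0,m,0)$ contributes. Hence $\rho\times\rho$ is irreducible. Over $\mathbb C$, apply the same argument to the holomorphic and antiholomorphic parameters. ∎

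## References

[AG] A. Aizenbud, D. Gourevitch, *Multiplicity free Jacquet modules*, Canad. Math. Bull. 55 (2012); arXiv:0910.3659.

[Au] A.-M. Aubert, *Dualité dans le groupe de Grothendieck de la catégorie des représentations lisses de longueur finie d'un groupe réductif p-adique*, Trans. AMS 347 (1995); erratum, 348 (1996).

[Ba] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).

[BC] M. Brito, V. Chari, *Higher order Kirillov–Reshetikhin modules, imaginary modules and monoidal categorification for $U_q(A_n^{(1)})$*, arXiv:2207.11731.

[CW] K. Y. Chan, K. D. Wong, *On the Lefschetz principle for $\mathrm{GL}(n,\mathbb C)$ and $\mathrm{GL}(m,\mathbb Q_p)$*, arXiv:2305.15766.

[De] P. Deligne, *Catégories tannakiennes*, The Grothendieck Festschrift II, Birkhäuser, 1990.

[DR] S. Doplicher, J. E. Roberts, *A new duality theory for compact groups*, Invent. Math. 98 (1989).

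[Dr] J. Droschl, *Socle formulas and pole orders in type A via vanishing cycles*, arXiv:2612.02107.

[DV] P. Dagar, M. K. Verma, *A note on Jacquet modules of general linear groups*, arXiv:2405.05719.

[Ja] C. Jantzen, *Jacquet modules of p-adic general linear groups*, Represent. Theory 11 (2007).

[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Simplicity of heads and socles of tensor products*, Compos. Math. 151 (2015).

[KKOP] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Localizations for quiver Hecke algebras*, arXiv:1901.09319.

[KM] A. Kleshchev, R. Muth, *Imaginary Schur–Weyl duality*, Mem. AMS 245 (2017).

[KV] A. Knapp, D. Vogan, *Cohomological Induction and Unitary Representations*, Princeton University Press, 1995.

[Le] B. Leclerc, *Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$*, Transform. Groups 8 (2003).

[LM1] E. Lapid, A. Mínguez, *Geometric conditions for □-irreducibility of certain representations of the general linear group over a non-archimedean local field*, Adv. Math. 339 (2018); arXiv:1605.08545.

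[LM2] E. Lapid, A. Mínguez, *Conjectures and results about parabolic induction of representations of $\mathrm{GL}_n(F)$*, Invent. Math. 222 (2020); arXiv:1911.04281.

[LM3] E. Lapid, A. Mínguez, *Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type A*, arXiv:2610.26764.

[Mi] A. Mínguez, *Sur l'irréductibilité d'une induite parabolique*, J. Reine Angew. Math. 629 (2009).

[SV] B. Speh, D. Vogan, *Reducibility of generalized principal series representations*, Acta Math. 145 (1980).

[Ta] M. Tadić, *On characters of irreducible unitary representations of general linear groups*, Abh. Math. Sem. Univ. Hamburg 65 (1995).

[Wd] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu 2 (2003).

[Wl] N. Wallach, *Real Reductive Groups II*, Academic Press, 1992.

[Ze] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
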